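\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\modp}{{\rm mod}(p)}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bg}{\mathbf g}
\newcommand{\p}{\mathbf p}
\newcommand{\sd}{\mathsf d}
\newcommand{\se}{\mathsf e}
\newcommand{\cB}{\mathcal B}
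\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\begin{document}

\title[Classical singularities mod $p$]{Classical singularities of area minimizing currents mod $p$ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, outside a closed countably $(m-2)$-rectifiable set, an $m$-dimensional area minimizing current $\modp$ is either a smooth minimal submanifold or a junction of smooth minimal sheets along a smooth common boundary. The modulus, the dimension and the codimension are arbitrary. More precisely, the $(m-1)$-dimensional stratum of the singular set consists of such junctions, apart from a countably $(m-3)$-rectifiable subset. The junctions are real analytic when the ambient manifold is. The main step is a unique continuation theorem at the free boundary, whose proof uses no center manifold.

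\smallskip
\noindent\textsc{AMS Math Subject Classification (2020):} 49Q15, 49Q05, 35R35, 35B60.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and main results}
Let $m,p\ge2$, let $\Sigma\subset\R^{m+n}$ be a complete $C^\infty$ submanifold of dimension $m+\bar n$, and let $\Omega\subset\R^{m+n}$ be open. Throughout, $T$ is an $m$-dimensional representative $\modp$ which is area minimizing $\modp$ in $\Sigma\cap\Omega$ and has no boundary $\modp$ in $\Omega$. The terminology is that of \cite{DHMS}.

Unlike a minimizing integral current, $T$ may be singular in codimension one. The model is an \emph{open book}: a cone $\sum_{i=1}^NQ_i\cur{\pi_i}$ whose \emph{pages} $\pi_i$ are distinct half-planes with the same oriented boundary. Its positive integer multiplicities and inner conormals $e_i$ satisfy
\begin{equation}\label{e:book}
Q_i<\frac p2,\qquad \sum_iQ_i=p,\qquad \sum_iQ_ie_i=0 .
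\end{equation}
Every nonflat minimizing cone with $m-1$ directions of invariance has this form, see \cite{DHMSS1,DMS}. We call $\Gamma$ the set of points where $T$ has an open book among its tangent cones. The basic structural question is whether $T$ looks like a curved open book at most of its singular points.

\begin{definition}
A point $q$ is a \emph{classical singularity} if, in some neighborhood of $q$, we have $T=\sum_{i=1}^NQ_i\cur{M_i}$, where:
\begin{itemize}
\item[(i)] the $M_i$ are minimal submanifolds of $\Sigma$, smooth up to a common smooth boundary which contains $q$, and otherwise disjoint;
\item[(ii)] along this boundary their conormals are distinct and satisfy \eqref{e:book}.
\end{itemize}
The set of classical singularities is denoted by $\sing_c(T)$.
\end{definition}

\begin{theorem}\label{t:main}
The set $\sing(T)\setminus\sing_c(T)$ is relatively closed in $\Omega$ and countably $(m-2)$-rectifiable. If $\Sigma$ is real analytic, so are the sheets and their common boundary at each classical singularity.
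\end{theorem}

The dimension $m-2$ is optimal, as shown by the product of $\R^{m-2}$ with two orthogonal $2$-planes in $\R^4$. The following was known before.
\begin{itemize}
\item[(a)] For $p=2$ there are no open books, and $\dim\sing(T)\le m-2$ \cite{Fed}. For $p=3$ the structure near $\Gamma$ is due to Taylor \cite{Tay} for surfaces in $\R^3$, and to Simon \cite{Sim} in general.
\item[(b)] For hypersurfaces, Theorem \ref{t:main} follows from the work of De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{DHMSS1,DHMSS2}, Minter and Wickramasekera \cite{MW}, and Skorobogatova \cite{Sko}. The case $p=4$ goes back to White \cite{Whi}. See \cite{MS,SSS} for further results.
\item[(c)] For all $p$ and $\bar n$, De Lellis, Hirsch, Marchese and Stuvard \cite{DHMS} proved $\dim\sing(T)\le m-1$. De Lellis, Minter and Skorobogatova \cite{DMS} then showed that $\Gamma$ is a $C^{1,\beta}$ submanifold, with unique tangent cones, and that $\sing(T)\setminus\Gamma$ is countably $(m-2)$-rectifiable.
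\end{itemize}

We build on (c). When $p\ge5$ and $\bar n\ge2$, those results do not describe $T$ near $\Gamma$. Over a page with $Q_i\ge2$ the current may have interior branch points, and these could a priori accumulate on a part of $\Gamma$ of positive measure. The higher regularity theory for junctions \cite{KNS} needs sheets to start from, so it does not apply there. We show that this behavior is confined to codimension two \emph{inside} $\Gamma$.

\begin{theorem}\label{t:junction}
The set $\Gamma\setminus\sing_c(T)$ is countably $(m-3)$-rectifiable. It is countable if $m=3$ and empty if $m=2$.
\end{theorem}

The closest results concern minimizing integral currents which take a \emph{prescribed} boundary with higher multiplicity. De Lellis, Nardulli and Steinbr\"uchel \cite{DNS} treated $m=2$, and Fleschler and Resende \cite{FR} obtained the dimension $m-3$ for one-sided boundary singularities. Both assume a boundary of class $C^{3,\kappa}$. Our boundary is free and only known to be $C^{1,\beta}$, and its smoothness is part of the conclusion.

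We do not prove that the dimension $m-3$ is attained, nor that the exceptional sets have locally finite measure. We also make no attempt to optimize the regularity of $\Sigma$.

\subsection{Plan of the paper}
Section \ref{s:guide} explains the strategy. In Part 1 we split $T$ into wings near $\Gamma$ and define their distance from single-valued minimal sheets. Part 2 contains the estimates relative to such sheets. In Part 3 we prove that the distance has a finite order of vanishing at every nonclassical point. Part 4 contains the blow-up analysis and the proofs of the two theorems.

\section{Unique continuation at the free boundary}\label{s:guide}

Near $q\in\Gamma$ the current is a sum of wings $T_i$, one for each page. Let $\bH(r)$ be the squared $L^2$ distance, at scale $r$, of the wings from the best single-valued minimal graphs with boundary $\Gamma$. The point $q$ is classical if $\bH(r)=0$ for some $r$. The difficulty is to exclude that $\bH$ is positive and vanishes to infinite order.

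Call $\eps$ the scale invariant size of $\bH^{1/2}$ at one radius. We make three observations.
\begin{itemize}
\item[(1)] A single family of minimal graphs is optimal at all slightly smaller radii and below, up to an error $\eps^{2+c}$.
\item[(2)] These graphs are balanced along $\Gamma$ up to $\eps^c$, so they lie within a power of $\eps$ of a smooth junction. The roughness of $\Gamma$ is then seen only in a thin layer, which carries energy $\eps^{2+c}$.
\item[(3)] Hence $\log\bH$ is almost convex in $\log r$ on any range where $\eps$ changes by a small power of itself. Such a range exists by Borel's growth lemma. It may be very short, but convexity allows us to double its length repeatedly.
\end{itemize}

The frequency function is Almgren's \cite{Alm,DS2}. We use it with variable coefficients as in \cite{GL}, and with a vector field tangent to the boundary as in \cite{AE,DDHM}. Comparison with the best smooth minimal surface was developed by Brena, De Lellis and Franceschini \cite{BDF}. In \cite{OAI} such surfaces are glued into a center manifold, whereas here they are never glued. The reason why two-dimensional blow-ups cannot occur is the one in \cite{DNS,FR}. The passage from frequency pinching to rectifiability follows ideas of \cite{NV,DMSV}.

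\section{Notation}
We write $\bB_r(q)$ for balls of $\R^{m+n}$. Points of $\R^m$ are $x=(t,s)\in\R^{m-1}\times\R$, and $B_r^+=\{|x|<r,\ s>0\}$. The trace on the tangent planes of $T$ of the Hessian in $\Sigma$ is $\Delta_T$. The exponents $c>0$ depend only on $m,n,p$ and on the number $\beta$ below. Multiplicative constants and smallness thresholds may also depend on $T$, $\Sigma$ and the base point $q$, but never on the scale.

\part{Wings and reference sheets}

\section{Preliminary reductions}

We use the results of \cite{DMS} in the following form.

\begin{theorem}[\cite{DMS}]\label{t:DMS}
The set $\sing(T)\setminus\Gamma$ is countably $(m-2)$-rectifiable. For some $\beta\in(0,1)$, the set $\Gamma$ is an $(m-1)$-dimensional $C^{1,\beta}$ submanifold. At each $q\in\Gamma$ the tangent cone $\bC_q$ is unique and, locally uniformly in $q\in\Gamma$, for small $r$
\begin{equation}\label{e:DMS}
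\dist_{\mathcal H}\big(\spt T\cap\bB_r(q),\ (q+\spt\bC_q)\cap\bB_r(q)\big)\le Cr^{1+\beta}.
\end{equation}
\end{theorem}

The decay is proved there for a two-sided $L^2$ excess. The monotonicity formula turns it into \eqref{e:DMS}, with a smaller $\beta$. Since the density is $p/2$ on $\Gamma$, the spine of $\bC_q$ is $T_q\Gamma$. Thus \eqref{e:DMS} also shows that $q\mapsto\spt\bC_q\cap\bB_1$ is locally $\beta$-H\"older. We fix
\[
\alpha:=\frac{\beta}{m+3}.
\]

Fix $q\in\Gamma$. Choose normal coordinates $(t,w)\in\R^{m-1}\times\R^{\bar n+1}$ on $\Sigma$ at $q$ in which the pages are $\{w=se_i,\ s\ge0\}$. Then $\Gamma=\{w=\gamma(t)\}$ with $\gamma(0)=0$ and $D\gamma(0)=0$. Let $\mathbf n(t)w$ be the component of $(0,w)$ normal to $\Gamma$ at $(t,\gamma(t))$, in the metric of $\Sigma$. Set
\begin{equation}\label{e:Phi}
\Phi(t,w):=(t,\gamma_{|w|}(t))+\mathbf n_{|w|}(t)w,
\end{equation}
where the subscript denotes convolution at scale $|w|$ with a fixed even mollifier. This is a $C^{1,\beta}$ chart, smooth off $\{w=0\}=\Phi^{-1}(\Gamma)$. The metric $\bg$ in this chart is $C^\beta$ and satisfies
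\begin{equation}\label{e:metric}
\bg(0)={\rm Id},\qquad |D^j\bg|\le C_j|w|^{\beta-j}\quad(j\ge1),\qquad \bg(\partial_t,\partial_w)=0\ \text{ on }\{w=0\}.
\end{equation}
When working with the $i$-th page we write $w=se_i+y$ with $y\perp e_i$, and $\p(t,w)=x=(t,s)$.

\begin{lemma}\label{l:wings}
Near $q$ we have $T=\sum_iT_i$, where in the chart $\Phi$
\begin{equation}\label{e:wedge}
\spt T_i\subset\{|y|\le C|x|^\beta s\}.
\end{equation}
Off $\Gamma$, the \emph{wing} $T_i$ is a minimizing integral cycle and $\p_\sharp T_i=Q_i\cur{\{s>0\}}$. Its mass ratios in balls of radius at most $s/2$, centered at points $(t,s,y)\in\spt T_i$, do not exceed $Q_i+\frac1{10}$.
\end{lemma}

\begin{proof}
Apply \eqref{e:DMS} at $\Phi(t,0)$ with radius $2|w|$, and use the H\"older continuity of the cones. This puts $\spt T$ in the union of the wedges \eqref{e:wedge}, which are disjoint off $\Gamma$. By the constancy lemma, the projection of $T_i$ has degree $Q_i$ $\modp$. The compactness theorem \cite[Proposition 5.2]{DHMS} then shows that the rescalings of $T$ at $q'\in\Gamma$ with radius $r$ converge to $\bC_q$, also as varifolds, when $(q',r)\to(q,0)$. With monotonicity, this gives the bound on the mass ratios.

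In particular the regular part of $T_i$ has multiplicity less than $p/2$, so it carries no integer boundary. The singular part off $\Gamma$ is $\mathcal H^{m-1}$-null by Theorem \ref{t:DMS}, and cannot support the flat chain $\partial T_i$. Finally, the mass bound forces the integer degree to be $Q_i$.
\end{proof}

\section{Reference sheets}

We shall dilate by $1/R$, with $R$ small, keeping the same names for the dilated objects. Set $\ba:=R^\alpha$. The dilated metric is $CR^\beta$-close to the Euclidean one in $C^\beta$, and the derivative bounds in \eqref{e:metric} gain a factor $R^\beta$.

On a half-ball of radius in $[\frac1{200},1]$, let $\mathcal X$ be the space of $C^{1,\alpha}$ maps into $e_i^\perp$ which vanish on $\{s=0\}$. Let $\mathcal Y$ be the space of functionals $\varphi\mapsto\int f\cdot D\varphi+f_0\cdot\varphi$, with the norm induced by $\|f\|_{C^\alpha}+\|s^{1-\alpha}f_0\|_\infty$. The first variation of the area of the graph of $h$ is denoted by $\cE(h)\in\mathcal Y$.

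\begin{lemma}\label{l:pde}
Let $R$ be small and $\|h\|_{\mathcal X}\le C\ba$.
\begin{itemize}
\item[(i)] There is $h^*\in\mathcal X$ with $\cE(h^*)=0$ and $\|h^*-h\|_{\mathcal X}\le C\|\cE(h)\|_{\mathcal Y}$.
\item[(ii)] Let $\cB$ be the bilinear form $D\cE(h)$, or an average of such forms. Then $\cB$ is coercive on $W^{1,2}_0$. If $\xi\in W^{1,2}(B_r^+)$ vanishes on $\{s=0\}$ and $\cB(\xi,\cdot)=0$, then
$\|\xi\|_{C^{1,\alpha}(B^+_{r'})}\le C(r-r')^{-C}\|\xi\|_{L^2(B_r^+)}$ for $r'<r$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\xi\in\mathcal X$ of norm one and $j\geq1$, the function $\partial_y^j\bg(x,h)[\xi,\dots,\xi]$ is $O(R^\beta s^\beta)$, with gradient $O(R^\beta s^{\beta-1})$. Hence $\cE:\mathcal X\to\mathcal Y$ has bounded $C^2$ norm near $0$, and $\|\cE(0)\|\le CR^\beta$. Moreover $D\cE(h)$ is $C\ba$-close to $-\Delta$. The latter has a bounded right inverse, obtained by extending the data and solving the Dirichlet problem in the half-space. The contraction principle gives (i).

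The coefficients of $\cB$ of order one and zero are $O(\ba s^{\beta-1})$ and $O(\ba s^{\beta-2})$. By Hardy's inequality, $\cB$ is therefore also a small perturbation of $-\Delta:W_0^{1,l}\to W^{-1,l}$ for each fixed $l\in[2,\infty)$. Claim (ii) follows from Caccioppoli's inequality and finitely many steps of the usual bootstrap with cutoff functions.
\end{proof}

\begin{definition}\label{d:ref}
In the undilated chart, a \emph{reference of radius $r$} is a family $h=(h_i)$ of maps $h_i:\overline{B_r^+}\to e_i^\perp$ which vanish on $\{s=0\}$, have minimal graphs, and satisfy $\|Dh_i\|_{C^\alpha}\le1-r^\alpha$. We set
\[
\bH(r):=\inf_h\sum_i\int_{\p^{-1}(B_r^+)}|y-h_i(x)|^2\,d\|T_i\|,\qquad
\ell(k):=-\frac12\log\big(e^{(m+2)k}\,\bH(e^{-k})\big).
\]
\end{definition}

References can be restricted, so $\bH$ is nondecreasing. Lemma \ref{l:pde}(i) with $h=0$, together with \eqref{e:wedge}, gives $\bH(r)\le Cr^{m+2+2\beta}$. Thus
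\begin{equation}\label{e:ell}
\ell(k)\ge\beta k-C,\qquad \ell(k')\ge\ell(k)-\tfrac{m+2}2(k'-k)\quad\text{for }k'\ge k .
\end{equation}

\part{Approximation by minimal sheets}

\section{Energy estimates}\label{s:energy}

\begin{assumption}\label{a:scale}
The number $k$ is large, $R=e^{-k}$, $\eps:=e^{-\ell(k)}>0$ and $\ell(k)^{-1/6}\le\theta\le1$. We dilate by $1/R$ and put $D_j:=B^+_{e^{-j\theta}}$ for real $j\geq0$. We fix a reference $h$ on $D_0$ with $\sum_i\int|y-h_i|^2d\|T_i\|\le2\eps^2$.
\end{assumption}

We write $A\lesssim B$ for $A\le C\theta^{-C}B$. Such factors are at most powers of $|\log\eps|$. A quantity is \emph{negligible} if it is $O(\eps^{2+c})$. The estimates of this section hold over $D_j$ for any fixed $j>0$. We work on one wing at a time, and $M=M_i$ is the graph of $h=h_i$.

Since $[Dh]_\alpha\le\ba$ and $\|h\|_{L^2}\le CR^\beta$, we have $\|h\|_{\mathcal X}\le C\ba$. With $\rho:=\min\{s,\theta\}$, interior estimates give $|D^jh|\le C\ba\rho^{1+\alpha-j}$ for $j\ge2$. The distance $\sd$ from $M$ equals $(1+O(\ba))|y-h|$. By \eqref{e:wedge} and the lower density bound, on $\spt T_i$ we have
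\begin{equation}\label{e:sup}
\sd\le C\ba s,\qquad \sd\le C\eps^{2/(m+2)},\qquad\text{and hence}\qquad \sd\le C\ba\rho .
\end{equation}
We also use Fermi coordinates $(\hat x,v)$ around $M$. Here $\hat x$ is the $x$-coordinate of the foot point, and $v$ is written in the normal frame obtained from $\partial_y$ by Gram--Schmidt. In these coordinates the metric is $C\ba$-close to the Euclidean one, and its derivatives of order $j\ge1$ are $O(\ba\rho^{\alpha-j})$. Let $\tau$ be the Euclidean norm of the tangential gradient of $v$, which is the unoriented tilt. Let $\vec e$ orient the $\hat x$-plane, and set
\[
\se^2:=|\vec T-\vec e\,|^2+\sd^2/\rho^2 ,
\]
with $\vec T$ normalized in the Euclidean norm of these coordinates.

\begin{proposition}\label{p:energy}
Let $\nu:=1-\alpha/2$. There are $\gamma_1>0$ and $l>2$ such that
\begin{gather}
\int s^{-\nu}\se^2\,d\|T_i\|\lesssim\eps^2,\qquad \|\sd\|_{L^l(\|T_i\|)}\lesssim\eps,\label{e:hardy}\\
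\|T_i\|\big(\{s\ge\eps^{1/(2m)},\ \se>\eps^{\gamma_1}\}\big)\le\eps^{2+\gamma_1}.\label{e:bad}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1: the unoriented tilt.} Regard $\Delta_T\frac12\sd^2$ as a function of $v$ and of the tangent plane. As $M$ is minimal, it vanishes to second order at $v=0$ and the tangent plane of $M$. For the Euclidean metric it equals $\tau^2$. Taylor's formula at scale $\rho$ gives
\[
\big|\Delta_T\tfrac12\sd^2-\tau^2\big|\le C\ba(\tau^2+\sd^2/\rho^2).
\]
We also have $|\nabla^T\sd|\le(1+C\ba)\tau$, $|\Delta_Ts|\le C\ba/s$ and $1-C\ba-C\tau^2\le|\nabla^Ts|^2\le1+C\ba$. Take a cutoff $\zeta(x)$ with $|\nabla\zeta|^2\le C\theta^{-2}\zeta$, and set
\[
X_1:=\int\zeta^2s^{-\nu}\tau^2\,d\|T_i\|,\qquad X_2:=\int\zeta^2s^{-\nu-2}\sd^2\,d\|T_i\| .
\]
Both are finite, because $\nu<1$ and $\|T_i\|(\{s<r\})\le Cr$. We test stationarity with
\[
\tfrac12\zeta^2\big(s^{-\nu}\nabla\sd^2-\sd^2\nabla s^{-\nu}\big)\qquad\text{and}\qquad \zeta^2\sd^2s^{-\nu-1}\nabla s .
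\]
These fields are $O(s^{1-\nu})$, so they can be cut off near $\Gamma$. For any fixed $\eta>0$ and small $R$ we get
\begin{align*}
X_1&\le\tfrac12\nu(\nu+1)X_2+\eta(X_1+X_2)+C\theta^{-C}\eps^2,\\
(\nu+1)X_2&\le2\sqrt{X_1X_2}+\eta(X_1+X_2)+C\theta^{-C}\eps^2 .
\end{align*}
Here the terms with $\nabla\zeta$ are handled by Young's inequality and by $|\nabla\zeta|^2s^{-\nu}\le\eta'\zeta^2s^{-2\nu}+C_{\eta'}\theta^{-4}$. Since $2\nu/(\nu+1)<1$, a small $\eta$ yields $X_1+X_2\lesssim\eps^2$. The Michael--Simon inequality for $\zeta\sd$ gives the $L^l$ bound.

{\bf Step 2: orientation.} Let $B\subset M$ be a ball whose radius is a small multiple of $\rho$. Push $(\tau^2+\sd^2/\rho^2)\|T_i\|$ forward by the Euclidean nearest point projection onto $M$, and call the result $\mathbf e$. Let $\lambda$ be small, but larger than a big multiple of the average of $\mathbf e$ on $4B$. For $z\in B$ let $r(z)\geq0$ be the supremum of the radii $r$, less than that of $B$, with $\mathbf e(\bB_r(z))\ge\lambda r^m$.

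Consider the nearby part of $T_i$ in the cylinder of radius $r>r(z)$ over $T_zM$. By \eqref{e:sup}, its nonoriented excess is at most
\begin{equation}\label{e:exc}
C\lambda+C\ba^2r^2/\rho^2 .
\end{equation}
At the top radius the oriented excess is less than $\frac12$, by Lemma \ref{l:wings}. Now \cite[Theorem 16.1]{DHMS} states that, if the oriented excess is less than $\frac12$ and the nonoriented one is small, then the former at half the radius is bounded by a multiple of the latter plus $Cr^2\|A_\Sigma\|^2_\infty$. By iteration, \eqref{e:exc} bounds the oriented excess too. In particular $\se^2\le C\lambda$ a.e.\ over $\{r(z)=0\}$. By Vitali's lemma, the remaining part lies in cylinders with radii $r_j$ comparable to stopping radii and $\sum r_j^m\le C\mathbf e(4B)/\lambda$.

Take first $\lambda$ to be a small constant. Over $\{r(z)=0\}$ we have $|\vec T-\vec e\,|\le C\tau$, so the integral of $\se^2$ over $B$ is at most $C\mathbf e(4B)$. This is trivially true also when the average of $\mathbf e$ is not small. Summing over a Whitney cover proves \eqref{e:hardy}.

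{\bf Step 3: large tilt.} Where $s\ge\eps^{1/(2m)}$ take $\lambda=\eps^{1/m}$. Then $r_j^m\le\eps^{5/4}$, so $r_j^2/\rho^2\le\lambda$ and the stopping cylinders have excess at most $C\lambda$. By the strong approximation theorem \cite[Theorem 15.1]{DHMS}, in each of them $T_i$ is a graph with Lipschitz constant $C\lambda^c$, outside a set of mass $C\lambda^{1+c}r_j^m$. These masses add up to $\lesssim\lambda^c\eps^2$. With \eqref{e:sup}, this proves \eqref{e:bad}.
\end{proof}

From now on $\delta:=\eps^{\sigma_0}$, with $\sigma_0>0$ so small that the finitely many powers of $1/\delta$ occurring below are absorbed by the powers of $\eps$ which were obtained independently of $\delta$. We record three consequences of \eqref{e:hardy}.
\begin{itemize}
\item[(N1)] The integral $\int_{\{s<4\delta\}}s^{\alpha-1}\se^2\,d\|T_i\|$ is negligible.
\item[(N2)] The integral of $\sd^2$ over a set of mass $O(\eps^c)$ is negligible.
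\item[(N3)] $\p_\sharp\|T_i\|$ is bounded by $C\,dx$ plus a measure of mass $\lesssim\eps^2$.
\end{itemize}

\section{Centering the reference}

\begin{proposition}\label{p:center}
There is a reference $h^*$ on $D_1$ such that, for each Borel set $A\subset D_1$ and each Borel map $\tilde h$,
\begin{equation}\label{e:center}
\int_{\p^{-1}(A)}|y-h_i^*(x)|^2\,d\|T_i\|\le\int_{\p^{-1}(A)}|y-\tilde h(x)|^2\,d\|T_i\|+C\eps^{2+c}.
\end{equation}
In particular $h^*$ attains $\bH(r)$, up to a negligible error, for every $r\le e^{-\theta}$.
\end{proposition}

\begin{proof}
We shrink the domain finitely many times between $D_0$ and $D_1$. Let $u:=y-h(x)$, and define its average by $Q_i\int\bar u\,\varphi\,dx=T_i(u\,\varphi(x)\,dx)$. Since $T_i$ is a cycle, the derivatives of $Q_i\bar u$ are obtained by replacing one $dx_j$ with $du$. Hence $\bar u\in BV_{loc}$ and $|D\bar u|+|\bar u|/\rho\le C\p_\sharp(\se\|T_i\|)$.

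Test stationarity with the vertical field $\varphi(x)$, compactly supported in $\{s>0\}$, and expand the integrand around $M$. The term of order zero integrates to $Q_i\cE(h)\varphi=0$. The term of order one integrates to $Q_i\cB(\bar u,\varphi)$, where $\cB=D\cE(h)$. The remainder is $O(\se^2(|D\varphi|+|\varphi|/\rho))$, trivially so where the tilt is not small. Therefore
\begin{equation}\label{e:avg}
|\cB(\bar u,\varphi)|\lesssim\eps^2\|\varphi\|_{C^1}.
\end{equation}

Let $U$ be the mollification of $\bar u$ at scale $\delta^{10}$. Let $\chi(s)$ be a cutoff which vanishes for $s\le\delta$ and equals $1$ for $s\ge2\delta$. By Cauchy--Schwarz, (N3) and \eqref{e:hardy}, the $L^2$ norm of $|DU|+|U|/s$ is $\lesssim\eps$ on $\{s>\delta\}$ and $O(\eps^{1+c})$ on $\{\delta<s<2\delta\}$.

For $\varphi\in W_0^{1,2}$ of norm one, Hardy's inequality then gives $\cB(\chi U,\varphi)=\cB(U,\chi\varphi)+O(\eps^{1+c})$. Moving the mollifier onto $\chi\varphi$ costs $\lesssim\delta^{10}\delta^{-4}\eps$, by the Lipschitz bounds for the coefficients on $\{s>\delta/2\}$. The mollified test function has $C^1$ norm at most $\delta^{-C}$, so \eqref{e:avg} yields $\cB(\chi U,\varphi)=O(\eps^{1+c})$.

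By Lemma \ref{l:pde}(ii), $\chi U$ is $O(\eps^{1+c})$-close in $W^{1,2}$ to a solution $\xi$ of $\cB(\xi,\cdot)=0$, and $\|\xi\|_{\mathcal X}\lesssim\eps$. Then $\|\cE(h+\xi)\|\lesssim\eps^2$, and Lemma \ref{l:pde}(i) provides a minimal graph $h^*$ with
\[
\|h^*-h\|_{\mathcal X}\lesssim\eps,\qquad\|\bar u-(h^*-h)\|_{L^1}\le C\eps^{1+c}.
\]
It is a reference on $D_1$. Indeed, the undilated norm in Definition \ref{d:ref} increases by $\lesssim R^{-\alpha}\eps$, while its allowed bound increases by $R^\alpha(1-e^{-\alpha\theta})$, and $\eps\le CR^\beta$.

Finally let $u^*:=y-h^*(x)$, and let $\hat u$ be its conditional expectation given $x$, with respect to $\|T_i\|$. The first integral in \eqref{e:center} exceeds the second by at most $\int|\hat u|^2d\|T_i\|$. The signed Jacobian of $\p$ differs by $O(\se)$ from a function of $x$ which is close to $1$. So the $L^1$ bound above gives $\|\hat u\|_{L^1}\le C\eps^{1+c}$. Also $\|\hat u\|_{L^l}\le\|u^*\|_{L^l}\lesssim\eps$, and interpolation concludes the proof.
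\end{proof}

Henceforth we replace $h$ with $h^*$. Section \ref{s:energy} applies to it over $D_j$ for every $j>1$.

\section{Smoothing the junction}

This is the step in which the wings interact.

\begin{proposition}\label{p:smooth}
On $D_{3/2}\cap\{s\ge\delta/2\}$, for $1\le j\le4$,
\begin{equation}\label{e:smooth}
|D^j\bg|(x,h_i(x))+|D^{j+1}h_i|(x)\le C(\ba+\eps^c)\,\theta^{-j}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: almost balancing.} Let $\eta_i$ be the inner conormal of $M_i$ along $\Gamma$, and let $X$ be a smooth field on $\Sigma$ supported in the region considered. The normal projection of $T_i$ to $M_i$ has degree $Q_i$. Hence the first variations of $T_i$ and of $Q_i\cur{M_i}$ along $X$ differ by at most $C\|X\|_{C^2}\int\se\,d\|T_i\|$. As $T$ is stationary and each $M_i$ is minimal,
\[
\Big|\int_\Gamma\Big\langle\sum_iQ_i\eta_i,X\Big\rangle\Big|\lesssim\eps\|X\|_{C^2}.
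\]
The $\eta_i$ are bounded in $C^\alpha$. Testing with bumps and interpolating, we find
\begin{equation}\label{e:balance}
\Big\|\sum_iQ_i\eta_i\Big\|_{C^{\alpha/2}}\le C\eps^c .
\end{equation}

{\bf Step 2: a fixed domain.} We use a partial hodograph transform in the spirit of \cite{KNS}. Return to the smooth normal coordinates. Center them at a point of $\Gamma$ and dilate a ball, whose radius is a small multiple of $\theta$, to unit size. There $M_i$ is a graph $y=f_i(t,s)$ over $\{s\ge e_i\cdot\gamma(t)\}$. We extend $f_i$ with $C^{1,\alpha}$ norm at most $C\ba$.

The map $\xi\mapsto(\xi-(\xi\cdot e_i)e_i)_i$ from $\R^{\bar n+1}$ to $\bigoplus_ie_i^\perp$ is injective, because there are at least three pages. Let $\mathcal V$ be its image and $\Xi$ a linear left inverse. To a map $u=(u_i)$ on a half-ball we associate the surfaces
\[
(t,s)\mapsto\big(t,\ (s+e_i\cdot\Xi u)\,e_i+u_i\big).
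\]
If $u\in\mathcal V$ on $\{s=0\}$, they have the common boundary $(t,\Xi u(t,0))$. The system $u_i=f_i(t,s+e_i\cdot\Xi u)$ has a unique solution by contraction. On $\{s=0\}$ it is the element of $\mathcal V$ with $\Xi u=\gamma$. So $u$ represents the $M_i$, and $\|u\|_{C^{1,\alpha}}\le C\ba$.

The total area, with weights $Q_i$, is $\int F(x,u,Du)$ with $F$ smooth. For the Euclidean metric,
\[
F=\sum_iQ_i\big(1+e_i\cdot\Xi\,\partial_su+\tfrac12|Du_i|^2\big)+O(|Du|^3),
\]
and the linear term vanishes by \eqref{e:book}. The linearized problem is thus Laplace's equation, with a Neumann condition on $\mathcal V$ and a Dirichlet condition on its orthogonal complement for the product $\sum Q_iu_i\cdot u_i'$. The actual $F$ is an $O(R)$ smooth perturbation.

At our $u$, the first variation along $\varphi$ with boundary values in $\mathcal V$ is $-\int_\Gamma\langle\sum Q_i\eta_i,\Xi\varphi\rangle$. It can be written as $\int f(t)\cdot\partial_s\varphi$, with $\|f\|_{C^{\alpha/2}}\le C\eps^c$ by \eqref{e:balance}. As in Lemma \ref{l:pde}(i), now with even and odd reflections, there is an exact critical point $u'$ with $\|u'-u\|_{C^1}\le C\eps^c$. Tangential difference quotients and Schauder estimates show that $u'$ is smooth up to $\{s=0\}$. On a smaller half-ball all its derivatives are $O(\ba)$.

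{\bf Step 3: conclusion.} Undo the last dilation. Then $\gamma$ and the $M_i$ are $C\eps^c$-close in $C^1$ to smooth $\gamma'$ and $M_i'$, whose derivatives of order $j+1$ are $O(\ba\theta^{-j})$. Build $\Phi'$ from $\gamma'$ by \eqref{e:Phi}. The mollifications are smooth even functions of the scale, so $\Phi'$ is smooth and obeys the same bounds for $j\geq1$.

On $\{s\ge\delta/2\}$ the derivatives of $\Phi-\Phi'$ are $O(\eps^c\delta^{-C})$. The same holds for the difference of the graphs $M_i$ and $M_i'$, by interpolation with the interior estimates at scale $\delta$. This proves \eqref{e:smooth} where $s$ is at most a small multiple of $\theta$. Elsewhere it follows from \eqref{e:metric} and the interior estimates.
\end{proof}

\begin{lemma}\label{l:classical}
If $\bH(r)=0$ for some $r>0$, then $q\in\sing_c(T)$. If $\Sigma$ is analytic, every classical singularity is analytic.
\end{lemma}

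\begin{proof}
The infimum defining $\bH(r)$ is attained, by Arzel\`a--Ascoli. The constancy theorem gives $T_i=Q_i\cur{M_i}$, and stationarity gives $\sum Q_i\eta_i=0$. Thus the map $u$ of Step 2 is itself a critical point, and it is smooth. If $\Sigma$ is analytic so is $F$, and then $u$ is analytic up to the boundary by \cite[Section 6.8]{Mor}.
\end{proof}

\part{Frequency and order of vanishing}

\section{A three radii inequality}

Let $\cG:=\{s\ge\delta,\ \se\le\eps^{\gamma_1}\}$. On $\cG$, the tangent plane of $T_i$ is described by its covariant slope $P:TM\to NM$. For a normal graph $v$ this is $\nabla^\perp v$. Let $\mu$ be the restriction of $\|T_i\|$ to $\cG$, multiplied by the Jacobian of the normal projection. Since $M$ is minimal, on $\cG$
\begin{equation}\label{e:area}
\|T_i\|=\Big(1+\tfrac12L+O\big(\delta^{-C}(|v|+|P|)^3\big)\Big)\mu,\qquad L:=|P|^2-\mathcal J(v,v),
\end{equation}
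where $\mathcal J$ is the potential of the Jacobi operator. In integrals against $\mu$, we write $x$ for $\hat x$, domains of integration refer to $\hat x$, and we sum over all wings.

On $M$ define
\[
Z:=\nabla_M\tfrac12|x|^2,\qquad \varpi:=\big|\nabla_M|x|\big|^2=1+O(\ba),\qquad Y:=Z/\varpi .
\]
Then $Y|x|=|x|$. By the last property in \eqref{e:metric}, and because $h=0$ on $\{s=0\}$, the field $Y$ is tangent to $\Gamma$.

Fix $\sigma\in(0,\alpha)$ so small that every negligible quantity below is $O(\eps^{2+10\sigma})$, and that $\ba+\eps^c\le C\bb$ in \eqref{e:smooth}, where
\[
\bb:=R^{\sigma\beta}.
\]

\begin{proposition}\label{p:three}
Under Assumption \ref{a:scale}, suppose that $\ell(k+3\theta)\le(1+\sigma)\ell(k)$. Set $\Delta_j:=\ell(k+(j+1)\theta)-\ell(k+j\theta)$. Then
\begin{equation}\label{e:three}
\Delta_3+\frac{\theta^2}{C\eps^2}\min_{\kappa\in\R}\int_{D_4}|PY-\kappa v|^2\,d\mu\ \le\ \Delta_2+C\bb\big(|\Delta_2|+\theta^{-3}\big).
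\end{equation}
\end{proposition}

\begin{proof}
Put $\Lambda:=C\bb\theta^{-1}$ and $K:=C\bb\theta^{-3}$. By Proposition \ref{p:smooth}, on $\{s\ge\delta/2\}$,
\begin{equation}\label{e:coeff}
|\nabla Y-{\rm Id}|+|\dv Z-m\varpi|\le\Lambda,\qquad|\mathcal J|+|\nabla\mathcal J|+|R^\perp|\le K,
\end{equation}
where $R^\perp$ is the normal curvature. For $r\in[e^{-4\theta},e^{-2\theta}]$ let $\psi:=\frac12(r^2-|x|^2)_+$, and define
\begin{align*}
H&:=r^{-m}\int_{B_r^+}\varpi|v|^2\,d\mu,& A&:=r^{-m}\int\psi L\,d\mu,\\
B&:=r^{-m}\int_{B_r^+}\varpi\,v\cdot PY\,d\mu,& G&:=r^{-m}\int_{B_r^+}\varpi|PY|^2\,d\mu .
\end{align*}
A dot denotes $r\frac d{dr}$, and $\approx$ denotes equality up to a negligible error, uniformly in $r$.

{\bf Step 1: first variations.} Let $\omega$ be the pullback of the volume form of $M$ by the normal projection. The degree of the projection is fixed. So $T_i$ is stationary for $S\mapsto\mathbf M(S)-S(\omega)$ under deformations which preserve $\Gamma$. The integrand of this functional vanishes to second order on $\{v=0,\ \vec T=\vec e\,\}$.

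We use deformations which preserve this set. The density of their first variation is $\lesssim s^{\alpha-1}\se^2$. The complement of $\cG$ therefore contributes a negligible error, by (N1) and \eqref{e:bad}. So does the cubic term in \eqref{e:area}.

The outer variation $\psi v$ gives
\begin{equation}\label{e:outer}
A\approx B .
\end{equation}
For the inner variation, write $Y=(Y^t,Y^s)$, and replace it on $\{s<\delta\}$ with
\[
Y_\delta(t,s):=\big(Y^t(t,\delta),\ \tfrac s\delta Y^s(t,\delta)\big).
\]
Tangency gives $|Y^s|\le Cs^\alpha$. Hence $Y_\delta$ is Lipschitz, is tangent to $\Gamma$, and has $|DY_\delta|\lesssim\delta^{\alpha-1}$. We move $\hat x$ along $\psi Y_\delta$. The vector $v$ is transported by the normal connection where $s\ge\delta/2$, is kept constant where $s\le\delta/4$, and we interpolate in between. We may differentiate under the integral sign up to $\Gamma$, since $s^{\alpha-1}$ is $\|T_i\|$-integrable. The result is
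\[
\int L\dv(\psi Y)-2\big\langle P\circ\nabla(\psi Y),P\big\rangle\,d\mu\ \approx\ O\Big(K\int\psi\,(|v||P|+|v|^2)\,d\mu\Big).
\]
On $B_r^+$ we have $\nabla\psi=-\varpi Y$ and $Y\psi=-|x|^2$. Moreover $r^{-m}\int\psi|P|^2d\mu\le A+CKH$. Using \eqref{e:coeff} and $K|v||P|\le\Lambda|P|^2+K^2\Lambda^{-1}|v|^2$, we get for a.e.\ $r$
\begin{equation}\label{e:inner}
\dot A\approx2G+O\big(\Lambda|A|+\bb\theta^{-5}H\big),\qquad A\ge-CKH .
\end{equation}
Finally, $T_i$ vanishes on $d(\phi\,|v|^2\,\iota_Z\omega)$, where $\phi:=\int_{r_1}^{r_2}r^{-m-1}\mathbf 1_{B_r^+}\,dr$. The form can be cut off in the layer, again by (N1). This gives
\begin{equation}\label{e:H}
H(r_2)-H(r_1)\approx\int_{r_1}^{r_2}(2B+\lambda H)\,\frac{dr}r,\qquad\text{with }|\lambda(r)|\le C\Lambda .
\end{equation}

{\bf Step 2: the frequency.} Set
\[
\tilde H(r):=H(e^{-4\theta})+2\eps^{2+8\sigma}+\int_{e^{-4\theta}}^r(2A+\lambda H)\,\frac{dr}r,\qquad\bI:=A/\tilde H .
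\]
By \eqref{e:outer} and \eqref{e:H},
\[
H+\eps^{2+8\sigma}\le\tilde H\le H+3\eps^{2+8\sigma}\le C\eps^2,\qquad(\log\tilde H)^{\displaystyle\cdot}=2\bI+O(\Lambda).
\]
By \eqref{e:outer} and Cauchy--Schwarz, $A^2/\tilde H\le B^2/H+C\eps^{2+12\sigma}$. Here $B^2/H$ is read as $0$ if $H=0$. Now \eqref{e:inner} gives
\[
\dot\bI\ge\frac{2(G-B^2/H)}{\tilde H}-C\Lambda|\bI|-C\bb\theta^{-5},\qquad\bI\ge-CK .
\]
Note that $G-B^2/H=\min_\kappa r^{-m}\int_{B_r^+}\varpi|PY-\kappa v|^2d\mu$. This is at least half of the minimum $\mathcal M$ in \eqref{e:three}.

Let $I_j$ be the integral of $\bI$ over $\log r\in[-(j+1)\theta,-j\theta]$. Integrate the differential inequality over intervals of length $\theta$, and then over their left endpoint. Using $|\bI|\le\bI+CK$, we obtain
\begin{equation}\label{e:I}
I_3+\frac{\theta^2\mathcal M}{C\eps^2}\le I_2+C\bb\big(|I_2|+\theta^{-3}\big).
\end{equation}

{\bf Step 3: comparison with $\bH$.} By \eqref{e:sup} and (N3), the sets $\{|\hat x|<r\}\cap\cG$ and $\p^{-1}(B_r^+)$ differ by mass $O(\eps^c)$. So (N2) and Proposition \ref{p:center} give
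\[
\tilde H(r)=(1+O(\ba))\,r^{-m}\bH(r)+O(\eps^{2+8\sigma}).
\]
By hypothesis $\bH(e^{-3\theta})\ge\eps^{2+2\sigma}/C$. Hence $I_2=\Delta_2+\theta+O(\bb)\le\sigma\ell(k)+C$. Since $\theta^{-3}\le\ell(k)^{1/2}$, \eqref{e:I} yields $I_3\le2\sigma\ell(k)$, and so $\tilde H(e^{-4\theta})\ge\eps^{2+6\sigma}/C$. The additive error is thus irrelevant at the smallest radius too, and $I_3=\Delta_3+\theta+O(\bb)$. Now \eqref{e:I} is \eqref{e:three}.
\end{proof}

\section{Finite order of vanishing}

\begin{theorem}\label{t:order}
If $q\in\Gamma\setminus\sing_c(T)$, then for all large integers $k$
\begin{equation}\label{e:order}
\beta/2\le\ell(k+1)-\ell(k)\le C .
\end{equation}
Moreover there are numbers $W_k\ge e^{-\sigma\beta k}$ with $\sum_kW_k<\infty$, and bounded numbers $\kappa_k$, such that at the scale $R=e^{-k}$, with $\theta=1$,
\begin{equation}\label{e:pinch}
\int_{D_4}|PY-\kappa_kv|^2\,d\mu\le CW_k\,\eps^2 .
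\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{l:classical}, $\bH>0$, so $\ell$ is locally bounded. Call a pair $(k,\theta)$ \emph{slow} if $\ell(k+3\theta)\le(1+\frac\sigma{10})\ell(k)$.

{\bf Step 1: a first slow pair.} Start from any large $k_0$. Let $\theta_j$ be the least power of $2$ which is at least $\ell(k_j)^{-1/7}$, and set $k_{j+1}:=k_j+3\theta_j$. If no pair $(k_j,\theta_j)$ were slow, $\ell(k_j)$ would grow geometrically and $k_j$ would stay bounded. This is impossible.

{\bf Step 2: doubling $\theta$.} Fix a multiple $J$ of $6$ with $(1+\frac\sigma{10})^{J/6}>1+\frac{J\sigma}5$. Let $(k,\theta)$ be slow, with $k$ large and $\theta\ge\frac12\ell(k)^{-1/7}$. By \eqref{e:ell}, the increments $\Delta_0,\Delta_1,\Delta_2$ are at most $\frac\sigma{10}\ell(k)+C$, and all $\Delta_j$ are at least $-C$.

We claim that $\Delta_j\le\frac\sigma5\ell(k)$ for $j\le J$. Indeed, this bound for three consecutive increments is enough to apply Proposition \ref{p:three} at $k+j\theta$. That bounds the next increment, and the accumulated errors are at most $CJ\bb\,\ell(k)$.

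Thus $\ell(k+J\theta)\le(1+\frac{J\sigma}5)\ell(k)$. By the choice of $J$, one of the pairs $(k+6j\theta,2\theta)$, $0\le j<J/6$, is slow. We repeat this until $\theta=1$. In total $k$ increases by at most $J$, so $\ell$ decreases at most by a constant and the lower bound on $\theta$ persists.

{\bf Step 3: $\theta=1$.} From the slow pair $(k,1)$ we keep applying Proposition \ref{p:three}. The errors now have the form $Ce^{-\sigma\beta(k+j)}(|\Delta_j|+1)$, with coefficients of small sum.

Suppose that $\Delta_j<\beta/2$ for a first $j\ge2$. Then the proposition continues to apply, because $\ell$ stays large by \eqref{e:ell}, and all later increments are at most $3\beta/4$. This contradicts $\ell(k')\ge\beta k'-C$. Hence the iteration never stops, and $\beta/2\le\Delta_j\le\frac\sigma5\ell(k)$ for all $j\ge2$.

By \eqref{e:ell}, $\ell(k'+3)-\ell(k')$ is then bounded for all large real $k'$. So the proposition applies at all large integers, and the same argument gives \eqref{e:order}. At the integer scale $k$ set $W_k:=\Delta_2-\Delta_3+Ce^{-\sigma\beta k}$ with $C$ large. The sum telescopes, and \eqref{e:three} gives the lower bound on $W_k$ and \eqref{e:pinch}. The minimizer $\kappa_k$ is bounded because $\int_{D_4}|P|^2d\mu\le C\eps^2\le C\int_{D_4}|v|^2d\mu$.
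\end{proof}

\part{Blow-up and rectifiability}

\section{Blow-up at a nonclassical point}

Let $q\in\Gamma\setminus\sing_c(T)$ and $\theta=1$. We identify $\R^{m-1}$ with $\{s=0\}$. At the integer scale $k$ consider the quadratic form
\[
\cQ_k(\lambda,z,\kappa):=\eps^{-2}\int_{D_5}|P(\lambda x-z)-\kappa v|^2\,d\mu,\qquad(\lambda,z,\kappa)\in\R\times\R^{m-1}\times\R .
\]
Since $Y=x+O(\ba)$, \eqref{e:pinch} gives $\cQ_k(1,0,\kappa_k)\to0$.

\begin{proposition}\label{p:blowup}
There is $c_q>0$ such that, for all large $k$, at most $m-2$ eigenvalues of $\cQ_k$ are less than $c_q$. In particular $m\ge3$.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, $\cQ_k$ converges to a form whose kernel has dimension at least $m-1$, and $\kappa_k\to\kappa_\infty$.

{\bf Step 1: the limit.} Work in Fermi coordinates over a ball compactly contained in $D_4$. There $T_i$ has Euclidean excess $O(\eps^2)$. By \eqref{e:bad}, its excess measure is at most $C\eps^{2\gamma_1}dx$ plus a measure of mass $C\eps^{2+\gamma_1}$. Apply the Lipschitz approximation \cite[Proposition 9.6]{DHMS}, which does not use minimality, with threshold $\eps^{\gamma_1/2}$. We get a $Q_i$-valued map $f_{i,k}$ with Lipschitz constant $o(1)$, whose graph differs from $T_i$ by negligible mass.

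Up to a subsequence, $f_{i,k}/\eps$ converges to a map $f_i$, strongly in $L^2_{loc}$ and weakly in $W^{1,2}_{loc}$. By \eqref{e:hardy}, $f_i\in W^{1,2}(D_4)$ has zero trace on $\{s=0\}$, and no $L^2$ mass is lost. By \eqref{e:order}, some $f_i$ is nontrivial on $D_5$. Using \eqref{e:center} with $\tilde h=h_i+\eps\varphi$ shows that each $f_i$ has zero average.

Each $f_i$ is locally Dir-minimizing, by the comparison argument in the proof of \cite[Theorem 13.1]{DHMS}. Indeed, approximate a better competitor by a Lipschitz map, multiply it by $\eps$, and join it to $f_{i,k}$ in a thin annulus. Fill a slice of the difference between $T_i$ and the graph of $f_{i,k}$ by the isoperimetric inequality, at cost $o(\eps^2)$. By the expansion \eqref{e:area}, all graphs involved have mass $Q_i|M|+\frac12{\rm Dir}+o(\eps^2)$ over the ball. So we would contradict the minimality of $T_i$.

{\bf Step 2: symmetries.} If $(\lambda,z,\kappa)$ lies in the kernel, the sheets of $f_i$ satisfy
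\[
Df_i\cdot(\lambda x-z)=\kappa f_i\qquad\text{a.e.\ in }D_5 .
\]
To see this, pass to the limit in the corresponding identity for the sum over the sheets of $\phi(f_{i,k}/\eps)$, with $\phi\in C^1_c$. The vector $(1,0,\kappa_\infty)$ shows that $f_i$ is homogeneous of degree $\kappa_\infty$. By \eqref{e:order}, $\kappa_\infty\ge1+\beta/2$.

For a kernel element with $\lambda=0$ we have $\partial_z|f_i|=\kappa|f_i|$. The two sides have different homogeneities, so $\kappa=0$ and $f_i$ is invariant along $z$. These elements form a space of dimension at least $m-2$.

{\bf Step 3: contradiction.} Take a nontrivial $f_i$ and extend it to the half-space by homogeneity. By Almgren's theorem \cite[Theorem 0.11]{DS1}, its interior singular set has dimension at most $m-2$. This set is invariant under dilations and under $m-2$ translations parallel to the boundary, so it is empty. Hence $f_i$ is a sum of harmonic sheets, any two of which either coincide or never meet.

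In polar coordinates on the remaining half-plane, each sheet is a constant vector times $r^{\kappa_\infty}\sin(\kappa_\infty\phi)$. As $\kappa_\infty>1$, all sheets vanish on the interior ray $\phi=\pi/\kappa_\infty$, so they coincide. Their average is zero, and therefore $f_i$ is trivial, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{t:junction} and \ref{t:main}}

By Proposition \ref{p:blowup} we may assume $m\ge3$. Write $\Gamma\setminus\sing_c(T)$ as a countable union of bounded sets $S$ with the following property. On $S$ the number of pages is constant, and all the constants and thresholds above are uniform, including $c_q$, $\sum_kW_k$ and the least angle between pages. Fix one such $S$ and put $r_k:=e^{-k-7}$.

\begin{lemma}\label{l:plane}
For every $q\in S$ and every large $k$ there is an affine $(m-3)$-plane $\mathcal L_{q,k}$ such that
\[
\dist(q',\mathcal L_{q,k})^2\le Cr_k^2\,W_k(q')\qquad\text{for all }q'\in S\cap\bB_{r_k}(q).
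\]
\end{lemma}

\begin{proof}
Primes denote the objects at $q'$, at the same scale. The pages at $q'$ are $CR^\beta$-close to those at $q$, and equal in number. So the two points have the same wings. The two charts differ by a translation and an isometry, up to an error $O(\ba)$ in $C^1$. Each of $M_i$ and $M_i'$ is thus a graph in both charts, and vertical distances equal true distances up to factors $1+O(\ba)$.

Apply \eqref{e:center} at $q'$ with $M_i$ as a competitor. With \eqref{e:order} this gives $\eps'\le C\eps$, and by symmetry $\eps\le C\eps'$. Let $\hat h_i$ represent $M_i'$ in the chart at $q$. The cylinders of the two charts through a half-ball of $M_i$ differ by mass $O(\eps^c)$. Hence the same inequality and (N2) give, over $D_{9/2}$,
\[
\int|y-\hat h_i|^2\,d\|T_i\|\le\int|y-h_i|^2\,d\|T_i\|+C\bb\eps^2 .
\]
Now use \eqref{e:center} at $q$ with the competitor $\frac12(h_i+\hat h_i)$. The parallelogram law yields $\|h_i-\hat h_i\|^2_{L^2}\le C\bb\eps^2$. Both maps solve the same system and vanish on $\{s=0\}$. So Lemma \ref{l:pde}(ii) gives $\|h_i-\hat h_i\|_{C^1}^2\le C\bb\eps^2$ on $D_{19/4}$.

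Consequently, on $\cG\cap\cG'$ the pairs $(v,P)$ and $(v',P')$, viewed in $\R^{m+n}$, differ by $O(\bb^{1/2}\eps)$. The set $\cG\setminus\cG'$ contributes a negligible amount, by (N1) and \eqref{e:bad}. If $z$ is the $t$-coordinate of $q'$, then $Y'=x-z+O(\ba)$. Thus \eqref{e:pinch} at $q'$ and $\bb\le W_k(q')$ imply
\[
\cQ_k\big(1,z,\kappa_k(q')\big)\le CW_k(q').
\]

Let $E$ be spanned by the first $m-2$ eigenvectors of $\cQ_k$. By Proposition \ref{p:blowup}, the vector $(1,z,\kappa_k(q'))$ lies within $CW_k(q')^{1/2}$ of $E$. If $W_k(q)$ is not small we may still assume it is, after a further countable subdivision of $S$, because $W_k(q)\to0$. Then $E$ nearly contains the bounded vector $(1,0,\kappa_k(q))$, so it is uniformly transversal to $\{\lambda=0\}$.

Hence $E\cap\{\lambda=1\}$ is an affine $(m-3)$-plane, and $z$ lies within $CW_k(q')^{1/2}$ of its projection to $\R^{m-1}$. The dilated $\Gamma$ is $CR^\beta$-close to its tangent plane, so undoing the dilation proves the lemma.
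\end{proof}

\begin{proof}[Proof of Theorem \ref{t:junction}]
Define
\[
w_k(z):=\sup\big\{r_k^{-2}\dist(z,\mathcal L_{q,k})^2:\ q\in S,\ |q-z|<r_k\big\}.
\]
These functions are lower semicontinuous on $\overline S$. By Lemma \ref{l:plane}, $\sum_kw_k\le C$ on $S$, and hence on $\overline S$.

Let $m=3$. If $q,q'\in S$ and $r_{k+1}\le|q-q'|<r_k$, then $w_k(q)+w_k(q')\ge\frac1{20}$. For each $k_0$, the points of $S$ where $w_k<\frac1{40}$ for all $k\ge k_0$ therefore form a discrete set. So $S$ is countable.

Let $m>3$ and $d:=m-3$. Let $F\subset\overline S$ be closed with $\mathcal H^d(F)<\infty$. Up to a null set, $F$ is a countable union of Borel sets on which the restriction $\mathfrak m$ of $\mathcal H^d$ satisfies $\mathfrak m(\bB_r(z))\le Cr^d$ for all balls. For $z\in\overline S$ and $r_{k+1}\le2r\le r_k$, using $\mathcal L_{q,k}$ with $q\in S$ close to $z$, we get
\[
\beta_{\mathfrak m}(z,r)^2:=\inf_{\mathcal L}\ r^{-d-2}\int_{\bB_r(z)}\dist(\cdot,\mathcal L)^2\,d\mathfrak m\le Cr^{-d}\int_{\bB_r(z)}w_k\,d\mathfrak m ,
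\]
where $\mathcal L$ ranges over affine $d$-planes. By Fubini's theorem, $\int_0^1\beta_{\mathfrak m}(z,r)^2\frac{dr}r<\infty$ for $\mathfrak m$-a.e.\ $z$. By the theorem of Azzam and Tolsa \cite{AT}, this condition implies that $\mathfrak m$ is rectifiable. Hence $F$ is rectifiable.

De Lellis and Fleschler \cite{DF} proved that a Souslin set is countably $d$-rectifiable if all its closed subsets of finite $\mathcal H^d$ measure are. So $\overline S$ is countably $(m-3)$-rectifiable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Classical singularities form a relatively open subset of the relatively closed set $\sing(T)$. The other singular points lie in $\sing(T)\setminus\Gamma$ or in $\Gamma\setminus\sing_c(T)$. The first set is countably $(m-2)$-rectifiable by Theorem \ref{t:DMS}, and the second is covered by Theorem \ref{t:junction}. Analyticity was proved in Lemma \ref{l:classical}.
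\end{proof}

\end{document}
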